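# Lê Numbers and Simultaneous Minimal Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a one-parameter family of hypersurface germs with arbitrary singularities and constant Lê numbers. We prove that every log minimal model of the special member extends over the family, without base change. If the special member has a minimal embedded resolution, with abelian quotient singularities allowed, then the family has a simultaneous embedded resolution. The proof counts components of contact loci, which we control by a Łojasiewicz inequality on a space of loops.

## 0. Introduction

A family of reduced plane curve germs has constant Milnor number exactly when one sequence of blowups resolves all of its members. Bernard Teissier [T2] began the search for a similar link between numerical invariants and simultaneous resolution in higher dimensions.

When the singularities are not isolated, the Milnor number is replaced by David Massey's Lê numbers [Ma]. Terence Gaffney and Robert Gassler [GG] treat them as the Segre numbers of the Jacobian ideal. Let $F(x,t)$ define a family of hypersurfaces through the origin of $\mathbb C^n$. By the principle of specialization in [GG], constancy of the Lê numbers implies that

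$$\frac{\partial F}{\partial t}\ \text{ is integrally dependent on }\ \Big(\frac{\partial F}{\partial x_1},\dots,\frac{\partial F}{\partial x_n}\Big).\tag{J}$$

This condition concerns limits of tangent hyperplanes. Our aim is to construct from it modifications of the total space that are adapted to the special member.

An arbitrary resolution of $f=F(x,0)$ may contain superfluous blowups, so we work with minimal models. These are the modifications $V$ of $(\mathbb C^n,0)$ on which the reduced total transform $D$ of $f$ is log canonical and $K_V+D$ is nef. Our main result, Theorem (4.3), says that under (J) *every minimal model of $f$ is the special fiber of a minimal model of $F$*. The components of $D$ extend one by one, with their multiplicities and discrepancies. There is no assumption on $n$ or on the singular locus, and $f$ need not be reduced.

As a consequence, if $f$ has a minimal embedded resolution, possibly with abelian quotient singularities, then (J) is *equivalent* to the existence of a simultaneous embedded resolution; see Theorem (5.3). The hypothesis involves the special member alone. It holds for hyperplane arrangements and for non-degenerate germs with a sufficiently dilated Newton polyhedron. For arbitrary $f$, we obtain a modification that is locally a product outside a subset of codimension three of its special fiber. We do not obtain a full simultaneous resolution in general; see (5.5).

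Earlier results on simultaneous resolution assume low dimension or restrict all members of the family. Henry Laufer [La] treated Gorenstein surface singularities of constant topological type, and $\mu$-constant families of surfaces in $\mathbb C^3$ were recently shown to be topologically trivial [OA]. Maximiliano Leyton-Álvarez, Hussein Mourtada and Mark Spivakovsky [LMS] resolved the $\mu$-constant families whose members are all Newton non-degenerate. Shihoko Ishii [Is] and János Kollár [Ko, Ch. 5] gave criteria for simultaneous canonical modifications in terms of plurigenera and intersection numbers. Those criteria concern the model with ample canonical class. Theorem (4.3) must also follow the divisors that the ample model contracts. It has content even when $f$ is log canonical and the ample model is the identity.

The proof owes several ideas to other work. Javier Fernández de Bobadilla and Tomasz Pełka [FP], building on Mark McLean [Mc], used Floer homology of the monodromy to prove that $\mu$-constant families are equimultiple. It was conjectured in [BFLN] that this Floer homology is the cohomology of contact loci. These papers suggested the argument of section 2, which replaces Floer theory by a truncation of Fourier series in the manner of Conley and Zehnder [CZ]. That divisors on minimal models give components of contact loci was proved in [BBLFP].

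The paper has five further sections. Section 1 collects the results we quote. Section 2 shows that contact loci have at least as many components over the total space as over the special fiber. Section 3 translates this into a statement about divisors. The main theorem is proved in section 4 and applied to resolutions in section 5.

## 1. Background

**(1.1)** (*Integral dependence*). Let $M=(\mathbb C^n\times\mathbb C,0)$, with coordinates $(x,t)$, and let $M_0=\{t=0\}$. A subscript $0$ denotes restriction to $t=0$. Throughout, $F\in\mathcal O_{M,0}$ satisfies $F(0)=0$ and $f=F_0\ne0$.

Condition (J) means that $|\partial_tF|\le\kappa|\partial_xF|$ near $0$ for some constant $\kappa$. Suppose that $F$ vanishes on the $t$-axis. Then (J) holds if the Lê numbers are constant along that axis [GG, (5.4), (5.5)], [Ma]. In particular, it holds for $\mu$-constant families of isolated singularities [T1].

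Combining (J) with the Łojasiewicz gradient inequality, we find $\theta\in[\frac12,1)$ and $C$ such that, near $0$,

$$|\partial_tF|\le\kappa\,|\partial_xF|,\qquad |F|^\theta\le C\,|\partial_xF|.\tag{1.1.1}$$

**(1.2)** (*Minimal models*). We use the terminology of [KM]. Spaces that are projective over a germ are germs along the fiber over $0$. So are their subvarieties and irreducible components. "Nef" and "ample" are meant relative to the base germ.

Let $h\neq0$ be a function vanishing at the origin of a smooth germ $Z$. A *model* of $h$ is a projective bimeromorphic map $V\to Z$, with $V$ normal, that is an isomorphism where $h\ne0$. Its *boundary* is the reduced divisor $D_V=(\operatorname{div}h)_{\rm red}$. The model is *minimal* if $(V,D_V)$ is log canonical and $K_V+D_V$ is nef. It is the *ample model* if moreover $K_V+D_V$ is ample. For reduced $h$, this is the log canonical modification of [OX].

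For a divisorial valuation $v=q\operatorname{ord}_E$, let $A(v)$ be its log discrepancy over $Z$. Thus $A(v)=q(1+e)$, where $e$ is the order of the Jacobian along $E$. Let $A_{V}(v)$ be its log discrepancy with respect to $(V,D_V)$, and put $N_E=\operatorname{ord}_Eh$.

We use the negativity lemma [KM, 3.39] in the following form. Let $p:\tilde V\to V$ be projective and bimeromorphic. Let $B$ and $H$ be $\mathbb Q$-Cartier divisors on $\tilde V$ and $V$. If $B$ is $p$-nef and $p_*B\le H$, then $B\le p^*H$.

Applying this in both directions, we see that the divisors $K_V+D_V$ of any two minimal models have the same pullback to a common resolution. Hence $A_V$ is the same for all minimal models, and every minimal model dominates the ample model.

We call a prime divisor $E$ over $Z$ *essential* for $h$ if $A_V(\operatorname{ord}_E)=0$. (This is not Nash's use of the word.) Boundary components of minimal models are essential, and every essential divisor has $N_E>0$.

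**(1.3)** (*Results from birational geometry*). We use the existence of log terminal and log canonical models for klt pairs over a bimeromorphic base [BCHM, Thm. 1.2, Cor. 1.4.3]. In the analytic setting this is due to Fujino [Fj, Thms. 1.7, 1.8, G].

Let $V$ be a model of $h$ with $(V,D_V)$ log canonical. For small rational $\epsilon>0$, the pair $(V,D_V-\epsilon\operatorname{div}h)$ is klt. Its log canonical class is that of $(V,D_V)$, because $\operatorname{div}h$ is principal. This gives the first four of the following facts.

(i) The ample model exists. It is the log canonical model of any log resolution of $h$. A $\mathbb Q$-factorial dlt minimal model also exists.

(ii) Given a minimal model $V$ and finitely many essential divisors, there is a $\mathbb Q$-factorial minimal model $V'\to V$ whose exceptional divisors are exactly those of the given ones that do not appear on $V$.

(iii) Let $V'\to V$ be a map of minimal models, with $V'$ $\mathbb Q$-factorial, and let $H$ be a divisor supported on $D_{V'}$. There is a bimeromorphic contraction $V'\dashrightarrow V''$ over $V$ such that the image $H''$ of $H$ is ample over $V$. Moreover, $\operatorname{ord}_EH''\le\operatorname{ord}_EH$ for every prime divisor $E$ on $V'$. To obtain $V''$, add a small positive multiple of $H$ to the klt boundary and take the log canonical model over $V$.

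(iv) On a minimal model, the structure sheaf and the sheaves of $\mathbb Q$-Cartier Weil divisors are Cohen–Macaulay [KM, 5.22, 5.25].

(v) Let $P$ be a subvariety of codimension two that lies on two boundary components $S$ and $G$ of a minimal model. Transversally to a general point of $P$, the pair is $(\mathbb C^2,\{uv=0\})/\mathbb Z_k$, where the action is free away from $0$ [KM, 4.15]. So no third component contains $P$, and $P$ has coefficient one in the different on $S$. If $S$ is Cartier there, then $k=1$.

**(1.4)** (*Micro-supports*). Sheaves have rational coefficients, and $SS$ denotes the micro-support of [KS]. We need four facts.

(i) If two terms of a distinguished triangle have micro-support in a closed conic set $\Lambda$, then so does the third.

(ii) Along a smooth boundary, the micro-support of the constant sheaf on an open set consists of the outward conormals. For a closed set it consists of the inward conormals. The micro-support of a tensor product lies in the fiberwise sum of the two micro-supports, provided these contain no opposite nonzero covectors. If $p$ is proper on the support of $\mathcal A$, every covector in $SS(Rp_!\mathcal A)$ pulls back to one in $SS(\mathcal A)$. See [KS, 5.3, 5.4.4, 5.4.14].

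(iii) Let $\mathcal G$ be a complex on an open subset of a vector space. Suppose that, for every locally closed $Z$, each class in $H_c^*(Z,\mathcal G)$ is in the image of some morphism $\mathcal A\to\mathcal G$ with $SS(\mathcal A)\subset\Lambda$. Then $SS(\mathcal G)\subset\Lambda$.

Indeed, by [KS, 5.1.1(3)], a covector lies outside the micro-support if and only if $H_c^*$ vanishes on a certain family of half-open truncated cones. For a covector outside $\Lambda$, the proof there produces one family that serves for all complexes with micro-support in $\Lambda$. One may also apply the criterion to a direct sum [KS, Ex. V.7]. The same family then serves for $\mathcal G$.

(iv) Verdier duality changes the sign of the micro-support of a constructible complex. If $i:M_0\to M$ is non-characteristic for $\mathcal G$, the Thom class induces an isomorphism $i^*\mathcal G[-2]\to i^!\mathcal G$ [KS, 5.4.13].

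## 2. Loops and Contact Loci

We show that $M_0$ is non-characteristic for the direct images of the contact loci. The inequalities (1.1.1) cannot be applied to jets directly, but they can be integrated along loops. We therefore approximate jets by Laurent polynomials. Only Corollary (2.5) is needed later.

**(2.1) Setup.** Assume (J) from here to the end of section 4. Choose $c>0$ so that $F$ is holomorphic, and (1.1.1) holds, near $\{|x|\le3c,\ |t|\le c\}$. Put $U=\{|x|<c,\ |t|<c\}$. Write real covectors as $\operatorname{Re}(\xi\,dx+\tau\,dt)$, and set

$$\Lambda=\{|\tau|\le2\kappa|\xi|\}\subset T^*U.$$

The letter $p$ denotes any projection to $U$. Call a locally closed set $Y\subset U\times\mathbb C^a$ *good* if $SS(Rp_!\mathbb Q_Y)\subset\Lambda$.

Fix $m\ge1$. Define functions $\Phi_0,\dots,\Phi_m$ on the relative jet space $U\times\mathbb C^{nm}$ by

$$F(x+\gamma_1z+\dots+\gamma_mz^m,\,t)=\Phi_0+\Phi_1z+\dots+\Phi_mz^m+\cdots.$$

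The *contact locus* is

$$\mathcal X=\{\Phi_0=\dots=\Phi_{m-1}=0,\ \Phi_m\ne0\}.$$

Its special fiber $\mathcal X_0$ is the contact locus of $f$. Both sets have analytic closures in $U\times\mathbb P^{nm}$. Their components are understood as germs along the fiber over $0$.

For small $\epsilon>0$, put $\ell=\lceil\epsilon^{-2}\rceil$ and $\delta=c/(1+\log\ell)$. Consider the Laurent polynomials

$$\gamma(z)=\sum_{0<|k|\le\ell}\gamma_kz^k=\gamma_+(z)+\gamma_-(z),\qquad\gamma_k\in\mathbb C^n.$$

Let $B^+$ be the product of the open balls $|\gamma_k|<\delta/k$, for $k>0$. Let $B^-$ be the product of the closed balls $|\gamma_k|\le\delta/|k|$, for $k<0$. On the closure of $B^+\times B^-$ we have $|\gamma_\pm(z)|\le c$ for $|z|=1$. So

$$\Phi(x,t,\gamma)=\frac1{2\pi i}\oint_{|z|=1}F(x+\gamma(z),t)\,\frac{dz}{z^{m+1}}$$

is holomorphic near $U\times\overline{B^+}\times B^-$. It equals $\Phi_m$ when $\gamma_-=0$. Finally, put

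$$\Omega_\epsilon=\{\operatorname{Re}\Phi>\epsilon\}\cap(U\times B^+\times B^-).$$

**(2.2) Lemma.** *For all sufficiently small $\epsilon$, the set $\Omega_\epsilon$ is good.*

**Proof.** Constants $C$ are independent of $\epsilon$, and $\|\cdot\|$ is the $L^2$ norm on the unit circle, of total mass one. Expand

$$\psi(z)=\partial_xF(x+\gamma(z),t)=\sum_{k\in\mathbb Z}w_kz^{m-k}.$$

Then $w_0=\partial\Phi/\partial x$, and $w_k=\partial\Phi/\partial\gamma_k$ for $0<|k|\le\ell$. Rotating $z$ through an angle $\phi$ multiplies $\Phi$ by $e^{im\phi}$. Hence

$$m\Phi=\sum_{0<|k|\le\ell}k\,\gamma_k\cdot w_k.\tag{2.2.1}$$

In particular, $\epsilon$ is a regular value of $\operatorname{Re}\Phi$.

Consider a point of $U\times\overline{B^+}\times B^-$ at which $\operatorname{Re}\Phi=\epsilon$ and

$$w_k=\operatorname{sgn}(k)\,a_k\bar\gamma_k\quad(0<|k|\le\ell),\tag{2.2.2}$$

where $a_k\ge0$, and $a_k=0$ unless $|\gamma_k|=\delta/|k|$. By (1.4)(ii), these are exactly the points at which the $\gamma$-component of $-d\operatorname{Re}\Phi$ can be cancelled by a covector in $SS(\mathbb Q_{U\times B^+\times B^-})$. It suffices to prove that, at such a point,

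$$w_0\ne0\quad\text{and}\quad|\partial\Phi/\partial t|\le2\kappa|w_0|.$$

The first assertion is the proviso in the estimate for tensor products. The second then places the micro-support of the direct image in $\Lambda$.

Substituting (2.2.2) into (2.2.1) gives $m\Phi=\delta\sum_{0<|k|\le\ell}|w_k|$. So $\Phi$ is real, it equals $\epsilon$, and

$$\sum_{0<|k|\le\ell}|w_k|=m\epsilon/\delta\le C\epsilon\log(1/\epsilon).$$

Since $|k\gamma_k|\le c$, we have $\|\psi'\|\le C\|\gamma'\|\le C\sqrt\ell$. For $|k|>\ell$ we have $|m-k|\ge\ell/2$. Therefore the terms of $\psi$ with $|k|>\ell$ have total norm at most $C/\sqrt\ell\le C\epsilon$. It follows that

$$\|\psi\|\le|w_0|+C\epsilon\log(1/\epsilon).$$

On the other hand, (1.1.1) and the inequality $1/\theta\le2$ give

$$\epsilon=|\Phi|\le\int|F|\le C\int|\psi|^{1/\theta}\le C\|\psi\|^{1/\theta}.$$

Thus $\|\psi\|\ge\epsilon^\theta/C$. Because $\theta<1$, we obtain $|w_0|\ge\|\psi\|/2>0$ for small $\epsilon$. Finally,

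$$|\partial\Phi/\partial t|\le\int|\partial_tF|\le\kappa\|\psi\|\le2\kappa|w_0|.\qquad\square$$

**(2.3) Lemma.** *The subset $Y=\{\operatorname{Re}\Phi_m>0\}$ of $U\times\mathbb C^{nm}$ is good.*

**Proof.** The set $\Omega_\epsilon\cap\{\gamma_-=0\}$ is closed in $\Omega_\epsilon$ and open in $Y\times\mathbb C^{n(\ell-m)}$. Restriction followed by extension by zero gives a morphism

$$Rp_!\mathbb Q_{\Omega_\epsilon}[2n(\ell-m)]\to Rp_!\mathbb Q_Y.\tag{2.3.1}$$

Let $Z\subset U$ be locally closed, and let $\alpha\in H_c^*(Y\cap p^{-1}Z)$. By (2.2) and (1.4)(iii), it suffices to lift $\alpha$ through (2.3.1) for small $\epsilon$. We now take all sets over $Z$.

For some $R\ge1$, the class $\alpha$ comes from the open set where $\operatorname{Re}\Phi_m>1/R$ and all $|\gamma_k|<R$. The maps $\gamma_k\mapsto\rho^k\gamma_k$, for $\rho>0$, form a flow on $Y$, so they fix $\alpha$. Put $\epsilon=\rho^m/2R$. Then the class corresponding to $\alpha$ on $Y\times\mathbb C^{n(\ell-m)}$ comes from the open set

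$$O=\{\operatorname{Re}\Phi_m>2\epsilon,\quad|\gamma_k|<R\rho^k\ \text{ for }1\le k\le\ell\}.$$

We claim that $O\times B^-\subset\Omega_\epsilon$ for small $\rho$. First, $\delta$ has the order of $1/\log(1/\rho)$, so $R\rho^k\le\delta/k$ for all $k\ge1$. Next, fix $s\in(0,1)$ with $Rs/(1-s)\le c$. On the annulus $1\le|z|\le s/\rho$ we have $|\gamma_+|\le c$ and $|\gamma_-|\le c/|z|$. So we may compute both $\Phi$ and $\Phi_m$ on the circle $|z|=s/\rho$. This gives

$$|\Phi-\Phi_m|\le C(\rho/s)^{m+1},$$

which is less than $\epsilon$ for small $\rho$. The claim follows.

Since $B^-$ is compact and contractible, restriction to $\gamma_-=0$ identifies $H_c^*(O\times B^-)$ with $H_c^*(O)$. As $O\times B^-$ is open in $\Omega_\epsilon$, extension by zero provides the required lift. $\square$

**(2.4) Proposition.** *The contact locus $\mathcal X$ is good.*

**Proof.** Consider a set, a closed subset of it, and the complement. By (1.4)(i), if two of these are good, so is the third. We show by induction on $m$ that $\mathcal X$ and $Y_m=\{\Phi_0=\dots=\Phi_m=0\}$ are good.

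The sets $\{|F|>\epsilon\}\subset U$ are good by (1.1.1). By (1.4)(iii), so is their union, and hence so is $Y_0=\{F=0\}$.

Assume that $Y'=Y_{m-1}\times\mathbb C^n$ is good. By (2.3), the set $Q=\{\operatorname{Re}\Phi_m\le0\}$ is good. We claim that $Rp_!\mathbb Q_{Q\setminus Y'}=0$. Divide the complement of $Y'$ into pieces according to the least $k<m$ with $\Phi_k\ne0$.

If $k=0$, then $\partial_xF\ne0$ by (1.1.1), and $\Phi_m$ is a nonconstant affine function of $\gamma_m$. If $k>0$, the substitution $z\mapsto z+sz^{m-k+1}$ is an automorphism of the jet space over $U$. It fixes $\Phi_0,\dots,\Phi_{m-1}$ and adds $ks\Phi_k$ to $\Phi_m$. In either case, each fiber of the piece is a product with $\mathbb C$, and $\Phi_m$ is the projection to $\mathbb C$. A closed half-plane has no cohomology with compact supports, so the claim holds.

Thus $Q\cap Y'$ is good, and so is $Y'\cap\{\operatorname{Re}\Phi_m>0\}$. Rescaling $z$ trivializes $\Phi_m:\mathcal X\to\mathbb C^*$ over a half-plane, a ray, or a slit plane, compatibly with $p$. Hence $\mathcal X\cap\{\Phi_m=1\}$ is good. Cutting $\mathbb C^*$ along a ray shows that $\mathcal X$ is good. Finally, $Y_m=Y'\setminus\mathcal X$ is good. $\square$

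**(2.5) Corollary.** *Let $\mathcal C_0$ be a set of components of $\mathcal X_0$. Let $\mathcal C$ be the set of components of $\mathcal X$ that contain some member of $\mathcal C_0$ with codimension one. Then $|\mathcal C|\ge|\mathcal C_0|$.*

**Proof.** We may assume that all members of $\mathcal C_0$ have the same dimension $d$. No nonzero conormal of $M_0$ lies in $\Lambda$. Apply (1.4)(iv) to the Verdier dual of $Rp_!\mathbb Q_{\mathcal X}$. We find that cap product with the Thom class is an isomorphism

$$H^{BM}_{2d+2}(\mathcal X)\to H^{BM}_{2d}(\mathcal X_0),$$

where both groups are direct limits over the neighborhoods of $0$ in $U$. Taking coefficients at general points of the members of $\mathcal C_0$ maps the second group onto $\mathbb Q^{\mathcal C_0}$.

Remove from $\mathcal X$ the components that contain no member of $\mathcal C_0$. The resulting open set $\mathcal X^\circ$ contains the general points of all members of $\mathcal C_0$. Its components have dimension at most $d+1$, and those of dimension $d+1$ correspond to the members of $\mathcal C$. Cap product commutes with restriction to open sets. So the surjection onto $\mathbb Q^{\mathcal C_0}$ factors through $H^{BM}_{2d+2}(\mathcal X^\circ)=\mathbb Q^{\mathcal C}$. $\square$

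## 3. Essential Divisors

We recall how components of contact loci give valuations. We then apply (2.5) to the components that come from essential divisors. The outcome is an inequality between two numbers of divisors, and the irreducibility of the special fiber of the ample model.

**(3.1)** (*Components and valuations*). Let $C$ be a component of $\mathcal X$ or of $\mathcal X_0$. For a function $g$, let $\operatorname{ord}_Cg$ be the least order of $g$ along an arc whose $m$-jet lies in $C$. Along these arcs $t$ is constant. We recall the description of [ELM].

Take a log resolution of $f$. After blowing up intersections, we may assume that $N_P+N_{P'}>m$ whenever two components $P$ and $P'$ of the total transform meet. An arc along which $f$ has order $m$ then lifts to an arc that meets just one component $P$. Its order of contact is $q=m/N_P$.

For each $P$, the $L$-jets of these lifted arcs form a connected manifold of codimension $q$. Let $e$ be the order of the Jacobian along $P$. For large $L$, the map from this manifold to the $L$-jets of $M_0$ has fibers of dimension $qe$. This is [DL, Lemma 3.4], whose proof is a computation in local coordinates. So the image has codimension $A(q\operatorname{ord}_P)$, and the generic order of a function $g$ along the corresponding arcs is $q\operatorname{ord}_Pg$.

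These finitely many images cover the preimage of $\mathcal X_0$. Each of them lies over a single component, and over each component one of them has full dimension. Hence, for every component $C$ of $\mathcal X_0$, the function $v=\operatorname{ord}_C$ is a divisorial valuation, and

$$v(f)=m,\qquad\operatorname{codim}C=A(v).$$

Distinct components give distinct prime divisors.

The same holds over $M$ for the components of $\mathcal X$ that are not contained in $\mathcal X_0$. Indeed, over small $t\ne0$, a log resolution of $tF$ is a smooth family of log resolutions, with constant multiplicities and Jacobian orders. For such a component, $v(t)=0$, $v(F)=m$, and the codimension in $U\times\mathbb C^{nm}$ is $A(v)$.

**(3.2) Setup.** Let $\pi:W^a\to M$ be the ample model of the function $tF$, and let $\Delta$ be its boundary. It is an isomorphism where $F\ne0$, since the log resolution in (1.3)(i) can be chosen to be one.

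Let $S$ be the normalization of the strict transform of $M_0$. A prime divisor of $S$ on which $f$ vanishes lies over a second component of $\Delta$. By (1.3)(v), adjunction therefore reads

$$(K_{W^a}+\Delta)|_S=K_S+D_S.$$

So $S$ is the ample model of $f$.

Choose $r>0$ such that $B=r(K_{W^a/M}+\Delta-\operatorname{div}tF)$ is Cartier and very ample over $M$. Since $\pi_*B\le0$, the sheaf $\mathfrak b=\pi_*\mathcal O(B)$ is an ideal, and $\mathfrak b\,\mathcal O_{W^a}=\mathcal O(B)$. By adjunction,

$$\mathfrak b_0\mathcal O_S=\mathcal O\big(r(K_{S/M_0}+D_S-\operatorname{div}f)\big).$$

Consequently, for divisorial valuations $v$ over $M$ and $u$ over $M_0$,

$$A(v)-v(tF)+v(\mathfrak b)/r=A_{W^a}(v)\ge0,\tag{3.2.1}$$

$$A(u)-u(f)+u(\mathfrak b_0)/r=A_S(u)\ge0.\tag{3.2.2}$$

Let $\mathcal P$ be the set of essential divisors of $f$. Let $\mathcal E$ be the set of essential divisors $E$ of $tF$ with $\operatorname{ord}_Et=0$. Let $\mathcal P_m$ and $\mathcal E_m$ be the subsets on which the multiplicity $N$ divides $m$.

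**(3.3) Lemma.** *We have $|\mathcal P_m|\le|\mathcal E_m|$, and $\mathcal P_m$ is finite. Moreover, let $P\in\mathcal P_m$ and $u=(m/N_P)\operatorname{ord}_P$. Then there is a divisorial valuation $v$ over $M$ such that*

$$v(t)=0,\qquad v(\mathfrak b)=u(\mathfrak b_0),\qquad v(g)\le u(g_0)\ \text{ for all }g\in\mathcal O_{M,0}.$$

**Proof.** Carry out (3.1) on a resolution that contains $P$. The arcs attached to $P$ lie over some component $C_P$ of $\mathcal X_0$. Its valuation $u'$ satisfies

$$u'(f)=u(f)=m,\qquad A(u')\le A(u),\qquad u'(\mathfrak b_0)\le u(\mathfrak b_0).$$

Since $A_S(u)=0$, formula (3.2.2) forces $A(u')=A(u)$. So the arcs attached to $P$ have full dimension over $C_P$, and $u'=u$. Hence $P\mapsto C_P$ is injective, and $\mathcal P_m$ is finite.

Let $C$ be a component of $\mathcal X$ that contains $C_P$ with codimension one. One exists by (2.5). It is not contained in $\mathcal X_0$. Its valuation $v$ satisfies $v(t)=0$, $v(F)=m$, $A(v)=A(u)$, and $v(g)\le u(g_0)$ for all $g$. By (3.2.1) and (3.2.2),

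$$0\le A_{W^a}(v)\le A_S(u)=0.$$

Therefore $v(\mathfrak b)=u(\mathfrak b_0)$, and the prime divisor of $v$ belongs to $\mathcal E_m$. Distinct components $C$ give distinct divisors. So the inequality follows from (2.5), applied to the set of all $C_P$. $\square$

**(3.4) Proposition.** *The strict transform of $M_0$ is the only component of $\operatorname{div}t$ on $W^a$.*

**Proof.** The divisor $\operatorname{div}t$ is connected, and it is Cohen–Macaulay by (1.3)(iv). Hence it is connected in codimension one. Suppose that it is reducible. Then some exceptional component $G$ meets the strict transform of $M_0$ along a subvariety $P$ of codimension two in $W^a$. As a divisor on $S$, this $P$ belongs to $\mathcal P$. Let $v$ be given by (3.3) for $m=N_P$ and $u=\operatorname{ord}_P$.

By (1.3)(v), some multiple $jG$ with $j>0$ is Cartier at a general point of $P$. For large $k$, the sheaf $\mathcal O(kB+jG)$ is generated by its sections. Choose a section $g$ that generates it at a general point of $P$. Since $G$ is exceptional, $g$ is a holomorphic function on $M$.

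A local equation of $jG$ vanishes on $P$, so $u(g_0)<k\,u(\mathfrak b_0)$. The center of $v$ is not contained in $G$, because $v(t)=0$. So $v(g)\ge k\,v(\mathfrak b)$. Together with (3.3), these inequalities give

$$k\,v(\mathfrak b)\le v(g)\le u(g_0)<k\,u(\mathfrak b_0)=k\,v(\mathfrak b),$$

a contradiction. $\square$

## 4. The Extension of Minimal Models

Restriction of divisors to the special fiber gives the inequality opposite to that of (3.3). Comparing the two, we obtain a bijection between $\mathcal E$ and $\mathcal P$. We then use the bijection to carry an ample divisor from a given minimal model of $f$ to the total space.

**(4.1)** (*Horizontal models*). Call a minimal model $W$ of $tF$ *horizontal* if every exceptional divisor of $W\to W^a$ belongs to $\mathcal E$. The constructions (1.3)(ii), applied to members of $\mathcal E$, and (1.3)(iii) preserve this property.

Let $W$ be horizontal. By (3.4), the Cartier divisor $W_0=\operatorname{div}t$ is irreducible and generically reduced. The boundary of $W$ is $W_0+D$, where $D=(\operatorname{div}F)_{\rm red}$. All components of $D$ belong to $\mathcal E$. Since $M$ is smooth, $W\to M$ is an isomorphism away from $D$.

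Every component $E$ of $D$ meets $W_0$. Let $P$ be a component of the intersection. By (1.3)(v), no other component of $D$ contains $P$. Also, at a general point of $P$, the space $W$ is smooth and $E$ and $W_0$ cross normally. Hence

$$N_P=N_E,\qquad A(\operatorname{ord}_P)=A(\operatorname{ord}_E),\qquad\operatorname{ord}_P(g_0)\ge\operatorname{ord}_E(g)\tag{4.1.1}$$

for all $g\in\mathcal O_{M,0}$.

The space $W_0$ is Cohen–Macaulay and smooth in codimension one, so it is normal. By adjunction it is a minimal model of $f$. In particular, $P\in\mathcal P$.

**(4.2) Proposition.** *There is a bijection $\sigma:\mathcal E\to\mathcal P$ such that $E\cap W_0=\sigma(E)$ on every horizontal model $W$ on which $E$ appears.*

**Proof.** Any finite subset of $\mathcal E_m$ appears on some horizontal model. By (4.1), its members cut out disjoint nonempty subsets of $\mathcal P_m$ on $W_0$. Hence $|\mathcal E_m|\le|\mathcal P_m|$. By (3.3), equality holds.

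Call a horizontal model *$m$-complete* if it is $\mathbb Q$-factorial and the components of $D$ are exactly the members of $\mathcal E_m$. On such a model, each $E\cap W_0$ must be irreducible, and $E\mapsto E\cap W_0$ is a bijection $\mathcal E_m\to\mathcal P_m$.

By (1.3)(ii), any horizontal model $W$ is dominated by an $m$-complete model $W'$, for sufficiently divisible $m$. The map $W'\to W$ is an isomorphism over a general point of each component $P$ of $D\cap W_0$. Indeed, $W$ is smooth there, so otherwise some exceptional divisor would have center $P$. But $t$ does not vanish on any such divisor.

It remains to show that two $m$-complete models $W^1$ and $W^2$ define the same bijection. Call the two bijections $\sigma_1$ and $\sigma_2$. Let $\mathfrak a$ be an ideal with $\mathfrak a\,\mathcal O_{W^1}=\mathcal O(-\sum a_EE)$, where the sum runs over $\mathcal E_m$. Restricting to $W^1_0$, and using (4.1.1) on $W^2$, we get

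$$\operatorname{ord}_{\sigma_1(E)}\mathfrak a_0=a_E\le\operatorname{ord}_{\sigma_2(E)}\mathfrak a_0.$$

The two sides have the same sum over $E$, so equality holds for every $E$. Thus the permutation $\sigma_1^{-1}\sigma_2$ fixes the vector $(a_E)$.

These vectors span $\mathbb Q^{\mathcal E_m}$. To see this, note that $W^1$ carries an ample exceptional divisor, since $M$ is smooth. Subtracting a multiple of $\operatorname{div}F$ makes all of its coefficients negative. Since $W^1$ is $\mathbb Q$-factorial, small rational changes of the coefficients preserve ampleness. Suitable multiples of the resulting divisors come from ideals. Hence $\sigma_1=\sigma_2$. $\square$

**(4.3) Theorem** (Extension of minimal models). *Assume that $F$ satisfies* (J), *for instance that it defines a family with constant Lê numbers. Let $V\to M_0$ be any minimal model of $f$. Then there is a minimal model $W\to M$ of $F$, with boundary $D$, such that:*

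(i) *the scheme-theoretic fiber $W_0$ is isomorphic to $V$ over $M_0$;*

(ii) *the pair $(W,D+W_0)$ is log canonical;*

(iii) *the rule $E\mapsto E\cap W_0$ is a bijection from the components of $D$ to those of $D_V$, and it preserves multiplicities and log discrepancies.*

**Proof.** Since $W_0$ is principal, a horizontal model is also a minimal model of $F$. It satisfies (ii) and (iii) by (4.1) and (4.2). So it suffices to find a horizontal model with special fiber $V$.

Choose an ample divisor $H_V$ on $V$ supported on $D_V$. Choose $m$ divisible by the multiplicities of all boundary components of $V$ and $W^a$. On an $m$-complete model, put

$$H=\sum_{E\in\mathcal E_m}h_EE,\qquad h_E=\operatorname{ord}_{\sigma(E)}H_V.$$

Apply (1.3)(iii) over $W^a$. We obtain a horizontal model $W$ on which the image $H_W$ of $H$ is ample over $W^a$. For every $E\in\mathcal E_m$ we have $\operatorname{ord}_EH_W\le h_E$, with equality if $E$ appears on $W$.

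Put $H_0=H_W|_{W_0}$. Pull $H_W$ back to an $m$-complete model that dominates $W$, and restrict to the special fiber. By (4.2), this gives $\operatorname{ord}_{\sigma(E)}H_0=\operatorname{ord}_EH_W$. Therefore

$$\operatorname{ord}_PH_0\le\operatorname{ord}_PH_V\quad\text{for all }P\in\mathcal P_m,\tag{4.3.1}$$

with equality if $P$ appears on $W_0$. Both orders vanish for prime divisors on which $f$ does not vanish.

Both $V$ and $W_0$ dominate the ample model $S$, and $H_V$ and $H_0$ are ample over $S$. Let $\tilde H_V$ and $\tilde H_0$ be their pullbacks to a common resolution. All components of $D_V$ belong to $\mathcal P_m$. So (4.3.1) and the negativity lemma over $V$ give $\tilde H_0\le\tilde H_V$. The case of equality in (4.3.1) and the negativity lemma over $W_0$ give $\tilde H_V\le\tilde H_0$.

Thus the two pullbacks are equal. The spaces $V$ and $W_0$ are then both the relative $\operatorname{Proj}$ over $S$ of the algebra of sections of this divisor. Hence $V\cong W_0$. $\square$

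**(4.4) Remark.** Extending the ample model is not enough for (4.3). For $F=x_1x_2-t$, the ample models of $f$ and $F$ are both identity maps. The blowup of the origin is a minimal model of $f$, but it is not the special fiber of a minimal model of $F$. In the proof, it is the inequality (2.5) that excludes this behavior.

## 5. Simultaneous Resolution

We show that the model of (4.3) is locally a product wherever its special fiber has normal crossings up to an abelian quotient. This leads to a criterion for simultaneous embedded resolution in terms of integral dependence.

**(5.1) Setup.** Let $V$ be a model of $f$. We say that $V$ has *quotient normal crossings* at $y\in D_V$ if there is an isomorphism of germs

$$(V,D_V,y)\cong(\mathbb C^n,\{u_1\cdots u_k=0\},0)/\Gamma.$$

Here $\Gamma$ is a finite diagonal group without reflections, and the $k$ branches lie on distinct components $P_1,\dots,P_k$ of $D_V$. If this holds at every point of $D_V$, we call $V$ an *embedded $\mathbb Q$-resolution*.

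A *simultaneous embedded resolution* is a smooth model of $F$ with the following property. At each point over $0$ there are coordinates $(u_1,\dots,u_n,t)$ in which $F$ is a monomial in the $u_i$.

**(5.2) Proposition.** *Assume* (J). *Let $V$ be a minimal model of $f$ whose boundary components are $\mathbb Q$-Cartier, and let $W$ be the model constructed in* (4.3). *If $V$ has quotient normal crossings at $y$, then near $y$ there is an isomorphism $W\cong V\times\mathbb C$ over the $t$-line that carries $F$ to $f$.*

**Proof.** First we show that the components of $D$ are $\mathbb Q$-Cartier. Let $W'\to W$ be a small $\mathbb Q$-factorialization. By (4.2), the map $W'_0\to V$ is also small. An ample divisor supported on the boundary of $W'_0$ is therefore the pullback of its image in $V$. So $W'_0\to V$ is finite. Hence $W'\to W$ is finite, and so it is an isomorphism.

Let $E_i$ be the component of $D$ that extends $P_i$. For $a\in\mathbb Z^k$, put

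$$\mathcal M_a=\mathcal O_W\Big(\sum a_iE_i\Big)_y.$$

This module is Cohen–Macaulay by (1.3)(iv). So $\mathcal M_a/t\mathcal M_a$ is reflexive on $V$. By (4.1), it agrees with $\mathcal O_V(\sum a_iP_i)_y$ in codimension one, and hence it equals this module.

The group $\Gamma$ has no reflections, and $V\setminus D_V$ is smooth. So $\Gamma$ acts freely where $u_1\cdots u_k\ne0$. It therefore acts faithfully on $(u_1,\dots,u_k)$, and each of its characters is that of a monomial $u^a$ with $a\in\mathbb Z^k$. Let $L\subset\mathbb Z^k$ be the lattice of invariant monomials. Then

$$\mathcal O_{\mathbb C^n,0}=\bigoplus_{a\in\mathbb Z^k/L}u^a\,\mathcal O_V\Big(\sum a_iP_i\Big)_y.$$

For $a\in L$, Nakayama's lemma shows that $\mathcal M_a$ is freely generated by a lift $\varphi_a$ of $u^{-a}$. Choose such lifts on a basis of $L$, and extend them multiplicatively. Form the algebra

$$\mathcal B=\Big(\bigoplus_{a\in\mathbb Z^k}\mathcal M_aT^a\Big)\Big/\big(\varphi_aT^a-1:\ a\in L\big).$$

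As a module, $\mathcal B$ is the sum of the $\mathcal M_a$ over a set of representatives of $\mathbb Z^k/L$. So it is finite over $\mathcal O_{W,y}$, and $t$ is a nonzerodivisor on it. The group $\Gamma$ acts on $\mathcal B$, with ring of invariants $\mathcal O_{W,y}$. The assignment $T_i\mapsto u_i$ identifies $\mathcal B/t\mathcal B$ with $\mathcal O_{\mathbb C^n,0}$.

Thus $\mathcal B$ is a regular analytic local ring. As coordinates we may take $t$, $T_1,\dots,T_k$, and eigenfunctions that lift $u_{k+1},\dots,u_n$. The function $F$ equals $\prod T_i^{N_{P_i}}$ times an invariant unit. Absorb a root of this unit into $T_1$, and pass to the quotient by $\Gamma$. $\square$

**(5.3) Theorem.** *Suppose that $f$ has an embedded $\mathbb Q$-resolution $V$ with $K_V+D_V$ nef. Then $F$ has a simultaneous embedded resolution if and only if it satisfies* (J). *In particular, every one-parameter deformation of $f$ with constant Lê numbers has a simultaneous embedded resolution. If $V$ is smooth, this resolution can be chosen with special fiber $V$.*

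**Proof.** Assume (J). The pair $(V,D_V)$ is log canonical, so $V$ is a minimal model. By (5.2), the model $W$ of (4.3) is locally a product at every point over $0$. If $V$ is smooth, we are done. Otherwise, apply to $(W,\operatorname{div}F)$ a log resolution that is functorial for smooth morphisms [Wl]. Over each local product $V\times\mathbb C$, it is the product of $\mathbb C$ with a log resolution of $(V,\operatorname{div}f)$. So it is a simultaneous embedded resolution.

Conversely, take coordinates $(u,t)$ on a simultaneous embedded resolution, as in (5.1). Differentiating $F$ with respect to $t$ at fixed $u$ gives

$$\partial_tF=-\sum_j\frac{\partial x_j}{\partial t}\,\partial_{x_j}F.$$

The coefficients are locally bounded, and the resolution is proper. Hence $|\partial_tF|\le\kappa|\partial_xF|$ near $0$. $\square$

**(5.4) Examples.** The hypothesis of (5.3) holds in the following cases. In none of them is anything assumed about the form of the nearby members.

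(1) Let $f$ be a product of linear forms, possibly repeated. Blow up the intersections of the hyperplanes in order of increasing dimension. The sheaf $\Omega^1_V(\log D_V)$ is generated by the $dx_j$ and the logarithmic differentials of the factors. So $K_V+D_V$ is nef.

(2) Let $f=x_1\cdots x_n\,g$, with $g$ convenient and Newton non-degenerate. Take the toric resolution given by a regular subdivision of the dual fan of $g$. Then $K_V+D_V$ is linearly equivalent to the strict transform of $\{g=0\}$, which is nef.

(3) Fix a convenient Newton polyhedron $\Pi$, and let $f$ be non-degenerate with polyhedron $k\Pi$. Let $H$ be the sum of the strict transforms of the coordinate hyperplanes. Choose a projective simplicial subdivision of the dual fan, without new rays, on which $-H$ is nef over the toric variety of that fan. This gives an embedded $\mathbb Q$-resolution $V$. We have $K_V+D_V\sim kH_\Pi-H$, where $H_\Pi$ is the pullback of the ample class attached to $\Pi$. This divisor is nef once $k$ is large in terms of $\Pi$.

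**(5.5) Remark.** For arbitrary $f$, take a $\mathbb Q$-factorial dlt minimal model $V$. At a general point of a codimension-two subvariety contained in $D_V$, a dlt pair has normal crossings or is a cyclic quotient of a smooth pair. So (4.3) and (5.2) give a model of the family that is locally a product outside a subset of codimension at least three in $V$.

At the remaining points we prove only what is stated in (4.3). For instance, if $f$ defines a rational singularity, then $M_0$ is its only minimal model, and (4.3) gives no information about its resolution.
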